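\documentclass[aps,pre,onecolumn,amsmath,amssymb]{revtex4-1}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Hm}{\mathsf{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\qedbox}{\hfill$\square$}

\begin{document}

\title{Proof of Exponential Fermi Acceleration by a Harmonically Oscillating Bar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exponential Fermi acceleration in a rectangle containing an oscillating bar is usually explained by a random walk in velocity space. Published proofs for the deterministic dynamics require the horizontal motion to be resonant with the bar. We treat the non-resonant billiard, for harmonic driving of any amplitude and frequency and, more generally, for any smooth periodic driving with nondegenerate turning points. For a set of horizontal speeds of density one at zero, we prove that most high-energy orbits accelerate exponentially forever. We also determine their growth rate, and that of every positive moment of the speed, up to an error that vanishes with the horizontal speed. The rates of typical orbits and of the mean speed are given in closed form for harmonic driving. It follows that the accelerating orbits have positive measure in the full phase space, and that every Maxwell ensemble gains energy exponentially.
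\end{abstract}

\maketitle

\section{Introduction}

Fermi acceleration, the unlimited growth of energy through collisions with moving scatterers, originated as a theory of cosmic rays \cite{Fermi}. Its simplest model, a particle between a static and a moving wall, does not accelerate under smooth periodic driving, because invariant curves confine the velocity \cite{LL}. Driven planar billiards escape this restriction, and simulations of them often show a power law for the mean energy \cite{LRA,LDS}.

Faster growth is possible. Gelfreich and Turaev constructed individual orbits with exponentially growing energy \cite{GT}. Shah, Turaev and Rom-Kedar observed exponential growth of whole ensembles in a rectangle with an oscillating bar \cite{STR}. They modeled it by sending the particle above or below the bar at random, with probabilities proportional to the two openings. This description, and the positivity of its logarithmic drift, were extended to other billiards in Refs.~\cite{GRST,GRT}. Liebchen \emph{et al.} \cite{Liebchen} interpreted each passage along the bar as motion on an invariant curve of the Fermi-Ulam model. They derived a symmetric random walk whose growth rate is about half of the one they measured. All these rate formulas rest on an assumption of randomness.

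The closest rigorous results concern a horizontal motion in $1{:}1$ resonance with the driving. Zhou proved exponential acceleration for two slits that create a trapping region \cite{Zhou}. Karagulyan and Zhou proved it for most high-energy orbits with a single slit, provided the slit moves fast at both instants at which the particle passes its edge \cite{KZ}. Resonance fixes the horizontal speed, so these orbits form a null set in the four-dimensional phase space. Without resonance the particle meets the edge at all phases of the driving. These include the turning points of the bar, where the hyperbolicity used in Ref.~\cite{KZ} is lost.

Here we overcome this difficulty for slow horizontal motion. The separation of two orbits obeys the equation of a quasiperiodic tight-binding chain, whose coefficients also depend on the sequence of chambers visited. We control this chain for all such sequences at once. The method adapts the exclusion of frequencies used for quasiperiodic cocycles \cite{Young} and the multiscale analysis of localization theory \cite{FSW,DK}. A counting argument then compares the billiard with the random walk of Ref.~\cite{STR} over arbitrarily long times.

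Section~\ref{sec:setup} defines the model and states the results. The chain is derived in section~\ref{sec:fum} and analyzed in section~\ref{sec:turn}. Section~\ref{sec:rw} contains the comparison with the random walk and the computation of the rates. Section~\ref{sec:conc} concludes.

\section{Setup and Results}\label{sec:setup}

A particle moves in a rectangle of length $L$ and height $H$. A horizontally centered bar of length $l<L$, parallel to the $x$-axis, oscillates vertically with frequency $\omega$. Collisions are elastic, and we discard the null set of singular orbits. We measure heights in units of $H$ and time in units of $1/\omega$.

The height $f(t)\in(0,1)$ of the bar is assumed to be of class $C^3$ with minimal period $2\pi$, and $\dot f$ is assumed to have only simple zeros. The main example is harmonic driving with amplitude $a$:
\begin{equation}\label{harm}
f(t)=\tfrac12(1+A\cos t),\qquad A=2a/H\in(0,1).
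\end{equation}
The chambers below and above the bar have widths $p_0=f$ and $p_1=1-f$.

The horizontal speed is conserved. Put
\begin{equation}
T=\omega L/|v_x|,\qquad \mu=l/L,\qquad \Delta=\mu T .
\end{equation}
Passage $j=0,1,\dots$ along the bar begins at time $t_{2j}$ and ends at time $t_{2j+1}$, where
\begin{equation}
t_k=\phi+e_kT,\qquad e_{2j}=j,\qquad e_{2j+1}=j+\mu .
\end{equation}
The pair $(\phi,T)$ is fixed by the horizontal initial data. Let $\sigma_j\in\{0,1\}$ be the chamber used in passage $j$, and let $v_n=|v_y(t_{2n})|$ be the vertical speed after $n$ passages. Sets of vertical states are measured by the area $dy\,dv_y$, which the dynamics preserves.

With an overbar denoting the average over $t\in[0,2\pi]$, define
\begin{equation}\label{rates}
K=\overline{\sum_\sigma p_\sigma(t)\ln\frac{p_\sigma(t)}{p_\sigma(t+\Delta)}},\qquad
\Lambda_q=\overline{\ln Z_q(t)},\qquad
Z_q(t)=\sum_\sigma\frac{p_\sigma(t)^{1+q}}{p_\sigma(t+\Delta)^{q}} .
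\end{equation}
These are the rates of the random walk of Ref.~\cite{STR}. Jensen's inequality gives $\Lambda_q\ge qK$.

Throughout, positive constants $c,C$ depend only on $f$ and $\mu$. Constants $C_T$ may also depend on $T$, and constants $D$ on $T$ and $\phi$.

\begin{theorem}\label{thm}
There is a set $\mathcal G\subset(0,\infty)$, whose complement has measure at most $CN^{-1/14}$ in each interval $[N,N+1]$, $N\geq1$, with the following properties. For every $T\in\mathcal G$ we have $K\ge 2T^{-1/7}$, and for almost every $\phi$ there are constants $V_0$ and $D$ such that:

(a) For $V\ge V_0$, all initial states with $V\le v_0\le V+1$, except for a set of measure at most $DV^{-1/2}$, satisfy
\begin{equation}
\limsup_{n\to\infty}\Big|\frac1n\ln v_n-K\Big|\le T^{-1/7}.
\end{equation}

(b) Consider an ensemble of vertical states at time $t_0$ with a bounded, compactly supported density. Suppose the density is bounded away from zero on a strip $V\le v_0\le V+1$ with $V\ge V_0$. Then for every $q>0$
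\begin{equation}
\limsup_{n\to\infty}\Big|\frac1n\ln\langle v_n^q\rangle-\Lambda_q\Big|\le(1+q)\,T^{-1/4}.
\end{equation}
\end{theorem}

The horizontal speeds with $T\in\mathcal G$ have density one at $v_x=0$. Rates per unit of physical time are obtained by multiplying by $|v_x|/L$.

\begin{corollary}\label{cor}
For every such driving law, the initial conditions $(x,y,v_x,v_y)$ whose energy grows exponentially form a set of infinite Lebesgue measure. Every ensemble with an almost everywhere positive density, for example a Maxwell ensemble at any temperature, satisfies $\liminf_{t\to\infty}t^{-1}\ln\langle E\rangle(t)>0$.
\end{corollary}

For the harmonic law \eqref{harm} the rates of typical orbits and of the mean speed are
\begin{align}
K&=\big(1-\sqrt{1-A^2}\big)(1-\cos\Delta),\label{Kharm}\\
\Lambda_1&=\ln\frac{2+A^2(1-2\cos\Delta)+2\sqrt{1+A^2(1-2\cos\Delta)-A^4\sin^2\Delta}}{\big(1+\sqrt{1-A^2}\big)^2}.\label{Lharm}
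\end{align}
For small amplitude, $\Lambda_1=2A^2\sin^2(\Delta/2)+O(A^4)$. At this order the phase-averaged step width of Ref.~\cite{Liebchen} yields $(4/\pi^2)\Lambda_1$, whereas the upper estimate of that paper yields $\Lambda_1$. Their simulation at $\omega=0.02$ has $T=1/2$ and lies outside the range of our theorem.

In all proofs $T$ is assumed large, in terms of $f$ and $\mu$ only.

\section{Connection with the Fermi-Ulam model}\label{sec:fum}

We combine the vertical coordinates into $\vartheta=y\operatorname{sgn}v_y\pmod 2$ and $w=|v_y|$. The area element is $d\vartheta\,dw$, and $\dot\vartheta=w$ between passages. Chamber $\sigma$ is the arc $|\vartheta-\sigma|<\ell$, where $\ell(t)=p_\sigma(t)$. Let $\xi\in(-\ell,\ell)$ be the representative of $\vartheta-\sigma$. If $z$ is the distance from the static wall of the chamber, then $\xi=z\operatorname{sgn}\dot z$. An index $k$ denotes values at time $t_k$, and we call $k$ a \emph{site}. The sites $2j$ and $2j+1$ both refer to the chamber $\sigma_j$.

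Inside a chamber the particle follows the Fermi-Ulam model. Its high-energy normal forms are known \cite{dSD,Zhou}, but we need only a simple version, which we derive. Use the standard variables $\zeta=z/\ell$, $\Pi=\ell\dot z-\dot\ell z$ and $d\tau=dt/\ell^2$. Between collisions,
\[
d\zeta/d\tau=\Pi,\qquad d\Pi/d\tau=-g\zeta,\qquad g=\ell^3\ddot\ell ,
\]
and a collision with either wall reverses $\Pi$. Hence $\Pi^2+g\zeta^2$ is continuous, with the bounded derivative $\zeta^2\,dg/d\tau$. It follows that, at all speeds,
\begin{equation}\label{apriori}
1+w\ \text{ changes by at most a factor } C_T \text{ during a passage.}
\end{equation}

Now let the entry speed be at least $W\ge C_T$. Put $J=|\Pi|=\ell w-\dot\ell\xi$ and $I=(J^2+g\zeta^2)^{1/2}$. Continue $\theta=\xi/\ell$ to a real variable through the collisions with the bar. Then $\zeta$ is the distance from $\theta$ to $2\mathbb Z$, and
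\[
\frac{d\theta}{d\tau}=\sqrt{I^2-g\zeta^2},\qquad \frac{dI}{d\tau}=\frac{\zeta^2}{2I}\frac{dg}{d\tau}.
\]
This vector field differs from $(I,0)$ by a term whose size and Lipschitz constant are $O(1/W)$. The same bounds hold for $I-J$. Passage $j$ lasts $\tau_j=\int_{t_{2j}}^{t_{2j+1}}\ell^{-2}dt$, which lies between $cT$ and $CT$. Therefore $J_{\rm out}=J_{\rm in}+O(C_T/W)$, which gives
\begin{equation}\label{speed}
v_{j+1}=\frac{\ell_{2j}}{\ell_{2j+1}}\,v_j+O(C_T).
\end{equation}
By Gronwall's inequality, the differences between two such orbits in the same chamber satisfy
\begin{equation}\label{shear}
\delta\theta_{\rm out}=\delta\theta_{\rm in}+\tau_j\,\delta J_{\rm in}+\text{error},\qquad
\delta J_{\rm out}=\delta J_{\rm in}+\text{error},
\end{equation}
with errors at most $(C_T/W)(|\delta\theta_{\rm in}|+|\delta J_{\rm in}|)$.

We next record how often the particle winds during \emph{step} $k$, which leads from $t_k$ to $t_{k+1}$. Define the real number
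\begin{equation}
X_{k+1}=\begin{cases}\ell_{k+1}\theta_{\rm out},&k=2j,\\ \sigma_j+\xi_k+(1-\mu)Tw_k,&k=2j+1.\end{cases}
\end{equation}
The real line splits into open \emph{cells}, on each of which $\xi_{k+1}=X_{k+1}-\text{const}$. For even $k$ the cells have length $2\ell_{k+1}$. For odd $k$ they belong alternately to the two chambers and repeat with period $2$. The initial chamber, together with the cells that contain the successive $X$'s up to $X_k$, forms the \emph{code up to $k$}.

Take two orbits that have the same chamber and the same $\xi$ at time $t_{2j_0}$, and the same code from then up to $k$. Put $x_i=\delta X_i$ for $2j_0<i\le k+1$, and $x_i=0$ for $i\le2j_0$. For $2j_0\le i\le k$ we also have $x_i=\delta\xi_i$. During the free flight from an odd site $i$,
\[
T\delta w_i=T\delta w_{i+1}=\frac{x_{i+1}-x_i}{1-\mu}.
\]
For a passage $i=2j$, put $\beta_j=T/\tau_j$. Up to the errors, Eq.~\eqref{shear} reads
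\[
T\delta w_i=\frac{T\dot\ell_i}{\ell_i}x_i+\frac{\beta_j}{\ell_i}\Big(\frac{x_{i+1}}{\ell_{i+1}}-\frac{x_i}{\ell_i}\Big),\qquad
T\delta w_{i+1}=\frac{T\dot\ell_{i+1}}{\ell_{i+1}}x_{i+1}+\frac{\beta_j}{\ell_{i+1}}\Big(\frac{x_{i+1}}{\ell_{i+1}}-\frac{x_i}{\ell_i}\Big).
\]
Equating the two expressions for each $\delta w_i$ gives
\begin{equation}\label{chain}
|(\Hm x)_i|\le\frac{C_T}{W}\big(|x_{i-1}|+|x_i|\big),\qquad 2j_0<i\le k .
\end{equation}
Here $W$ bounds the entry speeds of the passage containing $i$ from below. The symmetric matrix $\Hm$ is defined by $(\Hm x)_i=d_ix_i-b_ix_{i+1}-b_{i-1}x_{i-1}$ with
\begin{equation}\label{entries}
d_i=(-1)^{i+1}\frac{T\dot\ell_i}{\ell_i}+\frac{\beta_{\lfloor i/2\rfloor}}{\ell_i^2}+\frac1{1-\mu},\qquad
b_{2j}=\frac{\beta_j}{\ell_{2j}\ell_{2j+1}},\qquad b_{2j+1}=\frac1{1-\mu}.
\end{equation}
To bound the errors as in \eqref{chain}, we eliminated $\delta J_{\rm in}$ by the preceding free flight at an even site, and by the first equation in \eqref{shear} at an odd site. That equation also gives
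\begin{equation}\label{first}
cT|\delta v_{j_0}|\le|x_{2j_0+1}|\le CT|\delta v_{j_0}| .
\end{equation}

The matrix $\Hm$ depends on the orbit only through the \emph{word} $\sigma=(\sigma_j)$. We have $c\le b_i\le C$, while $|d_i|$ is of order $T$ except near the turning points $\dot f=0$. Regard the entries as functions of $(t_k,T)$ for a reference site $k$, with $T$ in a unit interval. Then $b_i$ and the last two terms of $d_i$ have Lipschitz constants at most $C(1+|i-k|)$. The first term of $d_i$ has Lipschitz constant at most $CT(1+|i-k|)$.

\section{Control of the turning points}\label{sec:turn}

Near a turning point the chain can have a localized, nearly exact zero mode, along which separations contract. We show that such modes are rare, whatever the word. Put
\[
\lambda=\lfloor T\rfloor^{1/6},\qquad m_s=2^s,\qquad r_s=36^s\qquad(s=0,1,\dots).
\]
A site $k\in\mathbb Z$ is \emph{$0$-critical} if $|\dot f(t_k)|\le\lambda^{-3}$. For $s\ge1$ it is \emph{$s$-critical} if, for some word and some interval $\Gamma$ with $k\in\Gamma\subset[k-m_s,k+m_s]$, there is a vector $\psi$ supported in $\Gamma$ such that
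\begin{equation}\label{mode}
\psi_k=1,\qquad|\psi_i|\le\lambda^{-|i-k|},\qquad|(\Hm\psi)_i|\le\lambda^{-m_s}\quad(i\in\Gamma).
\end{equation}

\begin{lemma}\label{par}
There is a set $\mathcal G$ with the measure bound of Theorem~\ref{thm} such that the following hold for $T\in\mathcal G$. The number $T/2\pi$ is irrational, and $K\ge2T^{-1/7}$. For all $\phi$ and $s$, distinct $s$-critical sites are more than $\lambda^2 72^{s+1}$ apart. For almost every $\phi$ there is $D_0\geq1$ such that
\begin{equation}\label{depth}
\lambda^{m_s}\le D_0(1+k)^4\quad\text{whenever $k\ge0$ is $s$-critical.}
\end{equation}
\end{lemma}

\emph{Proof.} Fix $\lfloor T\rfloor$, let $s\ge1$, and write $m=m_s$. By \eqref{mode} an $s$-critical site has $|d_k|\le C$. Hence $t_k$ has a representative $t$ modulo $2\pi$ within $C/T$ of a zero $t_*$ of $\dot f$. The \emph{type} of the site consists of $t_*$, the parity of $k$, the interval $\Gamma-k$, and the letters of the at most $m+1$ passages meeting $\Gamma$. There are at most $C8^m$ types.

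Suppose $(t,T)$ and $(t',T')$ realize the same type, with matrices $\Hm,\Hm'$ and vectors $\psi,\psi'$. By the symmetry of $\Hm'$,
\[
|\psi'\cdot(\Hm-\Hm')\psi|=|\psi'\cdot\Hm\psi-\psi\cdot\Hm'\psi'|\le6\lambda^{-m}.
\]
Let $h=|t-t'|+|T-T'|$ and $u=\dot p_\sigma/p_\sigma$, where $\sigma$ is the letter at site $k$. The diagonal entry at $k$ contributes $\pm T[u(t)-u(t')]+O(h)$ to the left side. Since $\dot u(t_*)\ne0$, the bracket has modulus at least $c|t-t'|$. By the decay in \eqref{mode} and the Lipschitz bounds, all other entries together contribute $O(T\lambda^{-2}h)$. Thus
\begin{equation}\label{trans}
|t-t'|\le C\lambda^{-2}|T-T'|+C\lambda^{-m}/T .
\end{equation}

Now suppose that, for some $\phi$, both $k$ and $k+\nu$ are $s$-critical with given types, where $\nu\geq1$. Their representatives satisfy $\tilde t=t+(e_{k+\nu}-e_k)T-2\pi n$. The integer $n$ takes at most $C\nu$ values, and $e_{k+\nu}-e_k\ge\nu\min(\mu,1-\mu)$. Apply \eqref{trans} at both sites. For each $n$, the possible values of $T$ then form a set of diameter at most $C\lambda^{-m}/(\nu T)$. Summing over $n$, the types, $\nu\le\lambda^272^{s+1}$ and $s\ge1$, we exclude a set of measure at most
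\[
\frac CT\sum_{s\ge1}\lambda^2\,72^{s+1}(64/\lambda)^{m_s}\le\frac CT .
\]
For $s=0$, the number $(e_{k+\nu}-e_k)T$ must lie within $C\lambda^{-3}$ of a difference of two zeros of $\dot f$. Summing over $\nu\le72\lambda^2$ excludes measure at most $C/\lambda$.

Pinsker's inequality and the minimality of the period give
\[
K\ge2\,\overline{[f(t+\Delta)-f(t)]^2}\ge c\operatorname{dist}(\mu T,2\pi\mathbb Z)^2 .
\]
The condition on $K$ therefore excludes measure at most $CT^{-1/14}$. Rational values of $T/2\pi$ form a null set.

Finally fix $T$. By \eqref{trans} with $T'=T$, a given site is $s$-critical on a set of phases $\phi$ of measure at most $C(8/\lambda)^m/T\le\lambda^{-m/2}$. The sum of these measures over $0\le k\le\lambda^{m_s/4}$ and over $s$ converges. The Borel-Cantelli lemma gives \eqref{depth}. \qedbox

\medskip
From now on we fix $T\in\mathcal G$ and such a phase $\phi$. Put $\eta_i=[4D_0^4(1+i)^{16}]^{-1}$. A sequence $x$ on $\mathbb Z$ is \emph{admissible} if it vanishes outside a finite or infinite interval $\Gamma_0$ of positive integers and, for some word,
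\begin{equation}\label{adm}
|(\Hm x)_i|\le\eta_i\big(|x_{i-1}|+|x_i|\big)\qquad(i\in\Gamma_0).
\end{equation}
Let $B$ be the union of the intervals $[k,k+r_{s+1})$ over all $s\ge0$ and all $s$-critical sites $k\ge0$. By Lemma~\ref{par},
\begin{equation}\label{dens}
|B\cap[0,n]|\le\sum_{s:\ \lambda^{m_s}\le D_0(1+n)^4}\Big(\frac{n}{\lambda^272^{s+1}}+1\Big)36^{s+1}\le\lambda^{-2}n+o(n).
\end{equation}

\begin{lemma}\label{grow}
(i) An admissible sequence with finite support vanishes identically. (ii) If $x$ is admissible and $k\notin B$, then $|x_i|\le|x_k|$ for all $i\le k$.
\end{lemma}

\emph{Proof.} Let $\gamma_s=1+2^{-s}$. Call $k$ an \emph{$s$-peak} if $x_k\ne0$ and
\[
|x_i|<\lambda^{\gamma_s|i-k|}|x_k|\qquad\text{for }0<|i-k|\le r_s .
\]
We show by induction that every $s$-peak is $s$-critical. At a $0$-peak, \eqref{adm} gives $|d_k|\le C\lambda^2$, so that $|\dot f(t_k)|\le C\lambda^{-4}\le\lambda^{-3}$.

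Let $k$ be an $(s+1)$-peak, and write $m=m_{s+1}$. Then $k$ is an $s$-peak and hence $s$-critical. By Lemma~\ref{par} and the induction hypothesis, no other site within distance $r_{s+1}$ of $k$ is an $s$-peak.

Start from a site $i$ with $0<|i-k|\le m+1$ and $x_i\ne0$. Suppose the current site differs from $k$ and lies within $r_{s+1}-r_s$ of it. Since it is not an $s$-peak, we can jump by some distance $\nu\in[1,r_s]$ so that $|x|$ grows by a factor of at least $\lambda^{\gamma_s\nu}$. No site is visited twice, so this process stops. If it stops at $k$, then $|x_i|\le\lambda^{-|i-k|}|x_k|$. Otherwise it stops at a distance $h$ from $k$ with $35\cdot36^s<h\le r_{s+1}$. Since $k$ is an $(s+1)$-peak, we then have
\[
|x_i|\le\lambda^{-\gamma_s(h-|i-k|)+\gamma_{s+1}h}|x_k|\le\lambda^{2|i-k|-2^{-s-1}h}|x_k|\le\lambda^{-|i-k|}|x_k| .
\]
The last inequality uses $2^{-s-1}h\ge3(m+1)$.

Let $\psi$ be the restriction of $x/x_k$ to $\Gamma=\Gamma_0\cap[k-m,k+m]$. It has the decay required in \eqref{mode}. For $i\in\Gamma$, Eq.~\eqref{depth} gives
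\[
\lambda^m\le D_0^2(1+k)^8\le D_0^2(1+i)^8(1+m)^8\le D_0^2(1+i)^8\lambda^{m/2},
\]
whence $\eta_i\le\lambda^{-m}/4$. Including the terms removed by the restriction, $|(\Hm\psi)_i|\le2\eta_i+C\lambda^{-m-1}\le\lambda^{-m}$. Thus $k$ is $(s+1)$-critical, which completes the induction.

For (i), a nonzero maximum of $|x|$ would be an $s$-peak for every $s$, contradicting \eqref{depth}. For (ii), suppose the maximum over $i\le k$ exceeds $|x_k|$ and is attained at $i<k$. Choose $s$ with $r_s\le k-i<r_{s+1}$. Then $i$ is an $s$-peak, hence $s$-critical, and so $k\in B$. \qedbox

\section{Random walk model and growth rates}\label{sec:rw}

Let $\PP$ be the law under which the letters are independent and $\sigma_j$ has probability $p_{\sigma_j}(t_{2j})$. Put
\[
S_n(\sigma)=\sum_{j<n}\ln\frac{p_{\sigma_j}(t_{2j})}{p_{\sigma_j}(t_{2j+1})} .
\]
We now compare this random walk with the billiard.

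Call passage $j$ \emph{fast} if $v_j\ge U_j=U(1+j)^{16}$. We choose $U=U(\phi,T)$ so large that two things hold. First, \eqref{chain} implies \eqref{adm} during fast passages. Second, by \eqref{speed},
\begin{equation}\label{log}
\big|\ln(v_n/v_{j_0})-(S_n-S_{j_0})\big|\le1\quad\text{if the passages } j_0,\dots,n-1 \text{ are fast.}
\end{equation}

Consider two orbits as in section~\ref{sec:fum}, with fast passages and a common code up to $k$. Their difference $x$ extends to an admissible sequence by solving $\Hm x=0$ beyond $k$. If $x_{k+1}=0$, we may instead extend it by zero. Lemma~\ref{grow}(i) and \eqref{first} then show that the orbits coincide. Thus, for fixed initial $\xi$ and fixed code up to $k$, \emph{$X_{k+1}$ is an injective function of the initial speed.}

Put $\rho_k=|d_k|/b_k$ and $M_k=\max_{i\le k}|x_i|$. For $k\notin B$ we have $\rho_k\ge c\lambda^3$, and Lemma~\ref{grow}(ii) gives
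\begin{equation}\label{expand}
M_k=|x_k|,\qquad M_{k+1}=|x_{k+1}|=\big(1+O(\lambda^{-3})\big)\rho_kM_k\qquad(k\notin B).
\end{equation}
For every $k$ we have $M_k\le M_{k+1}\le CTM_k$. Finally, define
\[
\kappa_{2j}=\ell_{2j}/\ell_{2j+1},\qquad\kappa_{2j+1}=\ell_{2j+1},\qquad\text{so that}\qquad\kappa_{2j}\kappa_{2j+1}=p_{\sigma_j}(t_{2j}).
\]
Both $\rho_k$ and $\kappa_k$ depend on the word only through the letter of the passage containing $k$.

\begin{lemma}\label{comp}
There are $\varepsilon=CT^{-1/3}\ln T$, a constant $D$, and a set $\mathcal N$ of passages with $|\mathcal N\cap[0,n)|\le C\lambda^{-2}n+o(n)$, such that the following hold.

(i) Let $0\le j_0<n$ and $V\geq0$. Consider the states at $t_{2j_0}$ with $V\le v_{j_0}\le V+1$ whose passages $j_0,\dots,n-1$ are fast and use prescribed chambers. They have measure at most $De^{\varepsilon n}\,\PP(\sigma_{j_0},\dots,\sigma_{n-1})$.

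(ii) Let $\sigma$ be a word of length $n$. Suppose that $Ve^{S_j(\sigma')-1}\ge U_j$ for all $j<n$ and all words $\sigma'$ agreeing with $\sigma$ outside $\mathcal N$. Let $\Omega(\sigma)$ be the set of states with $V\le v_0\le V+1$ whose first $n$ passages are fast and agree with $\sigma$ outside $\mathcal N$. Then $\Omega(\sigma)$ has measure at least $D^{-1}e^{-\varepsilon n}\,\PP(\sigma)$.
\end{lemma}

\emph{Proof.} In both parts we fix the initial chamber and the initial $\xi$, and estimate a set of initial speeds. Integration over $\xi$ then gives the result.

(i) The first step meets at most $CT$ cells, by \eqref{first}. For a common code up to $k$ we have $|x_k|<2\ell_k$ and $|x_{k-1}|<2$. By \eqref{chain}, $X_{k+1}$ then ranges over an interval of length at most $2\ell_k\rho_k+C$. This interval meets at most $\kappa_k\rho_k+C$ cells of the prescribed chamber. This number is at most $(1+C\lambda^{-3})\kappa_k\rho_k$ for $k\notin B$, and at most $CT\kappa_k$ for $k\in B$.

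Two orbits with the same code up to $2n-1$ have $M_{2n-1}\le2$. By \eqref{first} and \eqref{expand}, their initial speeds differ by at most
\[
C\prod_{2j_0<k<2n-1,\ k\notin B}\big[(1-C\lambda^{-3})\rho_k\big]^{-1}.
\]
When we multiply this diameter by the number of codes, the factors $\rho_k$ cancel. What remains is at most
\[
CT\,e^{C\lambda^{-3}n}\,(CT)^{|B\cap[0,2n]|}\prod_{j=j_0}^{n-1}p_{\sigma_j}(t_{2j}).
\]
Together with \eqref{dens}, this proves (i).

(ii) We construct a tree of open subintervals of $(V,V+1)$, called pieces. A piece of level $k$ has a constant code up to $k$, with letters agreeing with $\sigma$ outside $\mathcal N$. By the hypothesis and \eqref{log}, its passages are fast. On the piece, $X_1,\dots,X_{k+1}$ are continuous and injective, hence monotone. The preimages of the cells under $X_{k+1}$ are therefore intervals. We call them the children of the piece; there are at most $CT$ of them.

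Let $M_k\leq 2$ now denote the largest oscillation of $X_1,\dots,X_k$ on the piece. Our estimates for $M_k$ remain valid, as one sees by letting the two orbits approach the endpoints. A piece is \emph{full} if $X_k$ covers its entire cell, in which case $M_k\ge\lambda^{-1}$. We use three facts.
\begin{enumerate}
\item Some child has $M_{k+1}\ge M_k/(CT)\geq\lambda^{-7}M_k$, because oscillations add up over the children.
\item If $k\notin B$, some child is full or has $M_{k+1}\ge\lambda^2M_k$. Indeed, $X_{k+1}$ oscillates by at least $c\lambda^3M_k$, and without a full child there are at most two children.
\item If $k\notin B$ and the piece is full, then $X_{k+1}$ oscillates by at least $2\ell_k\rho_k-C$. So there are at least $(1-C\lambda^{-3})\kappa_k\rho_k$ full children, and for odd $k$ there are this many in each chamber.
\end{enumerate}

Define a counter by $Q_1=0$ and
\[
Q_{k+1}=\begin{cases}Q_k+8,&k\in B,\\ \max(Q_k-1,0),&k\notin B.\end{cases}
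\]
Call step $k\ge1$ \emph{clean} if $k\notin B$ and $Q_k=0$. Among the steps $1,\dots,2n$ at most $9|B\cap[0,2n]|$ are not clean. Let $\mathcal N$ consist of $0$ and of all $j\geq1$ for which one of the steps $2j-1$, $2j$, $2j+1$ is not clean. It has the stated density by \eqref{dens}.

Begin with one full piece of level $1$, which exists by \eqref{first}. At a clean step keep the full children given by fact 3, in the chamber prescribed by $\sigma$ if the step is odd. At any other step keep one child, chosen by fact 1 if $k\in B$ and by fact 2 otherwise. By induction, a piece of level $k$ is full if $Q_k=0$, and has $M_k\ge\lambda^{-Q_k}$ otherwise. Note that for $Q_k=1$ the second alternative in fact 2 is impossible, since $M_{k+1}\le2$.

Give each piece the weight $\prod\rho_k^{-1}$, taken over its earlier clean steps. At a clean step, the weights of the retained children sum to at least $(1-C\lambda^{-3})\kappa_k$ times the weight of the parent. At other steps the weight is unchanged. Hence the total weight at level $2n-1$ is at least
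\[
e^{-C\lambda^{-3}n}\,c^{\,1+|\mathcal N\cap[0,n)|}\,\PP(\sigma).
\]
Each piece of that level has $M_{2n-1}\ge\lambda^{-1-Q_{2n-1}}$, where $Q_{2n-1}\le8|B\cap[0,2n]|$. By \eqref{first} and the upper bounds on $M_{k+1}/M_k$, its length is at least its weight times
\[
e^{-C\lambda^{-3}n}\,T^{-C(1+|B\cap[0,2n]|)} .
\]
Summing over these disjoint pieces and using \eqref{dens} proves (ii). \qedbox

\medskip
We can now compute the rates. Since $T/2\pi$ is irrational, the phases $t_{2j}$ are equidistributed. Under $\PP$, the mean of $S_n$ is therefore $nK+o(n)$, and the mean of $e^{qS_n}$ is
\[
\prod_{j<n}Z_q(t_{2j})=e^{n\Lambda_q+o(n)}.
\]
We will use Hoeffding's inequality \cite{Hoeffding}: a sum of $n$ independent variables bounded by $C$ deviates from its mean by $h$ or more with probability at most $2e^{-h^2/(2C^2n)}$. Put $\delta=T^{-1/7}$, so that $K\geq2\delta$ and $\varepsilon=o(\delta^2)$ as $T\to\infty$.

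\medskip
\emph{Proof of Theorem~\ref{thm}(a).} Write $\tilde f(t)=f(t+\Delta)$ and $\tilde p_\sigma(t)=p_\sigma(t+\Delta)$. We have
\[
Z_{-1/2}=\sum_\sigma\sqrt{p_\sigma\tilde p_\sigma}\le1-\tfrac14(f-\tilde f)^2,\qquad K\le C\,\overline{(f-\tilde f)^2}.
\]
Thus $\Lambda_{-1/2}\le-cK\le-3\varepsilon$.

Let $V\ge U$. If $n$ is the first passage that is not fast, then $S_n\le1+\ln(U_n/V)$ by \eqref{log}. We apply Lemma~\ref{comp}(i), and Markov's inequality to $e^{-S_n/2}$. The states having some passage that is not fast then have measure at most
\[
\sum_{n\geq1}De^{\varepsilon n}(U_n/V)^{1/2}e^{-2\varepsilon n}\le DV^{-1/2}.
\]
Among the remaining states, those with $|S_n-nK|>\delta n$ have measure at most $De^{(\varepsilon-c\delta^2)n}$, by Lemma~\ref{comp}(i) and Hoeffding's inequality. This bound is summable in $n$. The Borel-Cantelli lemma and \eqref{log} finish the proof. \qedbox

\medskip
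\emph{Proof of Theorem~\ref{thm}(b).} For the upper bound, assign to each orbit the smallest $j_0\le n$ such that the passages $j_0,\dots,n-1$ are all fast. If $j_0=0$, then $v_0$ is bounded by the support of the ensemble. Otherwise $v_{j_0}\le D(1+n)^{16}$ by \eqref{apriori}. By area preservation, the density at $t_{2j_0}$ is bounded by the initial maximum.

Cover the possible values of $v_{j_0}$ by unit strips, and apply Lemma~\ref{comp}(i) and \eqref{log}. The orbits with a given $j_0$ contribute to $\langle v_n^q\rangle$ at most a polynomial in $n$ times
\[
e^{\varepsilon n}\prod_{j=j_0}^{n-1}Z_q(t_{2j}).
\]
Jensen's inequality gives $Z_q\ge1$, so we may extend the product down to $j=0$. Summing over $j_0$ yields $\limsup n^{-1}\ln\langle v_n^q\rangle\le\Lambda_q+\varepsilon$.

For the lower bound, use the tilted product law
\[
\PP_q(\sigma)=\PP(\sigma)\,e^{qS_n(\sigma)}\Big/\prod_{j<n}Z_q(t_{2j}).
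\]
Since $\ln Z_q$ is convex in $q$, tilting does not decrease the mean of any increment of $S$. Hoeffding's inequality and a union bound give a constant $D$, independent of $n$ and $q$, with the following property: the words satisfying $S_j\ge\delta j-D$ for all $j\le n$ have $\PP_q$-probability at least $1/2$.

Changing letters in $\mathcal N$ changes $S_j$ by at most $C|\mathcal N\cap[0,j)|\le\delta j/2+D$. So all these words satisfy the hypothesis of Lemma~\ref{comp}(ii), once $V$ exceeds a constant $V_0\geq U$. On $\Omega(\sigma)$ we have
\[
\ln v_n\ge S_n(\sigma)-C|\mathcal N\cap[0,n)|-1 .
\]
Each state belongs to at most $2^{|\mathcal N\cap[0,n)|}$ of the sets $\Omega(\sigma)$. Summing over the selected words gives
\[
\liminf_{n\to\infty} n^{-1}\ln\langle v_n^q\rangle\ge\Lambda_q-C(1+q)\varepsilon .
\]
Since $C\varepsilon\le T^{-1/4}$ for large $T$, the proof is complete. \qedbox

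\medskip
\emph{Proof of Corollary~\ref{cor}.} The pair $(\phi,T)$ depends on $(x,v_x)$ through a piecewise diffeomorphism. The vertical state is carried to the first entry time with its area preserved. For each pair covered by Theorem~\ref{thm}, part (a) gives an infinite area of states with $\liminf n^{-1}\ln v_n\ge T^{-1/7}$. By \eqref{apriori} the growth is also exponential in continuous time, and Fubini's theorem gives the first claim.

The accelerating set is a countable union of sets on which $|v_y(t)|\ge e^{t/k}$ for all $t\ge k$, with $k\in\mathbb N$. One of these has positive measure. It carries positive mass in any ensemble with an almost everywhere positive density, which gives the second claim. \qedbox

\medskip
It remains to evaluate \eqref{rates} for harmonic driving. For $\alpha>|\beta|$,
\begin{equation}\label{fourier}
\ln(\alpha+\beta\cos t)=\ln\frac{\alpha+\sqrt{\alpha^2-\beta^2}}2+\frac{2\beta\cos t}{\alpha+\sqrt{\alpha^2-\beta^2}}+\text{higher harmonics}.
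\end{equation}
With $p_{0,1}=(1\pm A\cos t)/2$, this shows that the average of $\sum_\sigma p_\sigma(t)\ln p_\sigma(t+\Delta)$ equals a constant plus $(1-\sqrt{1-A^2})\cos\Delta$. Equation~\eqref{Kharm} follows. Furthermore,
\[
Z_1(t)=\frac{1+A^2\cos^2t-2A^2\cos t\cos(t+\Delta)}{1-A^2\cos^2(t+\Delta)} .
\]
The numerator has the form $\alpha+\beta\cos(2t+\text{const})$ with $\alpha=1+A^2(\frac12-\cos\Delta)$ and $\beta=\frac12A^2\sqrt{5-4\cos\Delta}$. Applying \eqref{fourier} to the numerator and to the two linear factors of the denominator gives Eq.~\eqref{Lharm}.

\section{Conclusion}\label{sec:conc}

We have proved that a harmonically oscillating bar of any amplitude and frequency accelerates a set of orbits of positive measure exponentially. No randomness is added to the dynamics, and no resonance is imposed. For most slow horizontal speeds, the random walk with probabilities proportional to the chamber widths gives the rate of typical high-energy orbits and of all positive moments, up to errors that are powers of $1/T$. The turning points of the bar do interrupt the expansion of phase space. However, the interruptions occupy at most a fraction of order $T^{-1/3}$ of the passages, uniformly over all sequences of chambers.

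Three questions remain open here. We have not shown that the rates converge and equal $K$ and $\Lambda_q$ exactly at finite $T$. We do not treat horizontal speeds with $T$ of order one, where the diagonal of $\Hm$ no longer dominates. Finally, the lower bounds need particles above the speed $V_0$, so they say nothing about ensembles confined initially to low energies.

\begin{thebibliography}{99}
\bibitem{Fermi} E. Fermi, Phys. Rev. {\bf 75}, 1169 (1949).
\bibitem{LL} A. J. Lichtenberg and M. A. Lieberman, \emph{Regular and Chaotic Dynamics} (Springer, New York, 1992).
\bibitem{LRA} A. Loskutov, A. B. Ryabov, and L. G. Akinshin, J. Phys. A {\bf 33}, 7973 (2000).
\bibitem{LDS} F. Lenz, F. K. Diakonos, and P. Schmelcher, Phys. Rev. Lett. {\bf 100}, 014103 (2008).
\bibitem{GT} V. Gelfreich and D. Turaev, J. Phys. A {\bf 41}, 212003 (2008).
\bibitem{STR} K. Shah, D. Turaev, and V. Rom-Kedar, Phys. Rev. E {\bf 81}, 056205 (2010).
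\bibitem{GRST} V. Gelfreich, V. Rom-Kedar, K. Shah, and D. Turaev, Phys. Rev. Lett. {\bf 106}, 074101 (2011).
\bibitem{GRT} V. Gelfreich, V. Rom-Kedar, and D. Turaev, Chaos {\bf 22}, 033116 (2012).
\bibitem{Liebchen} B. Liebchen, R. B\"uchner, C. Petri, F. K. Diakonos, F. Lenz, and P. Schmelcher, \emph{Phase space interpretation of exponential Fermi acceleration}, arXiv:1107.3509 (2011).
\bibitem{Zhou} J. Zhou, \emph{A rectangular billiard with moving slits}, Nonlinearity {\bf 33}, 1542 (2020); arXiv:1907.11756.
\bibitem{KZ} D. Karagulyan and J. Zhou, \emph{Exponential Fermi acceleration in a switching billiard}, Commun. Math. Phys. {\bf 397}, 901 (2023); arXiv:2110.11530.
\bibitem{Young} L.-S. Young, Ergodic Theory Dynam. Systems {\bf 17}, 483 (1997).
\bibitem{FSW} J. Fr\"ohlich, T. Spencer, and P. Wittwer, Commun. Math. Phys. {\bf 132}, 5 (1990).
\bibitem{DK} H. von Dreifus and A. Klein, Commun. Math. Phys. {\bf 124}, 285 (1989).
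\bibitem{dSD} J. De Simoi and D. Dolgopyat, Chaos {\bf 22}, 026124 (2012).
\bibitem{Hoeffding} W. Hoeffding, J. Amer. Statist. Assoc. {\bf 58}, 13 (1963).
\end{thebibliography}

\end{document}
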